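\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Perc}{\mathbf{P}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\var}{var}

\title{Efficient group synchronization on every graph\\ with $O(\log\log n)$ extra measurements per edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

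\begin{document}
\maketitle

\begin{abstract}
The vertices of an $n$-vertex graph carry unknown elements $\theta_u$ of a finite group, and each edge $uv$ carries independent noisy measurements of $\theta_u^{-1}\theta_v$. Efficient algorithms that approach the information-theoretic limit of weak recovery have required a special graph, such as a random graph, a planar graph or a lattice. We give one algorithm for all graphs and all finite groups. Fix $\eta>0$. From $(1+\eta)m+O(\log\log n)$ measurements per edge, it estimates every ratio $\theta_u^{-1}\theta_v$ in polynomial time, as accurately as the Bayes estimator does from $m$ measurements per edge, up to an inverse polynomial error. It uses no side information. Hence, to leading order, there is no information--computation gap on any graph whose statistical threshold is much larger than $\log\log n$. When all pairs can be weakly recovered, the algorithm also samples the posterior in total variation. The main step is an algorithmic converse to the information--percolation bound of Abbe--Boix and Polyanskiy--Wu.
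\end{abstract}

\section{Introduction and main results}

In group synchronization, one tries to recover group elements placed on the vertices of a graph from noisy ratios measured along its edges. The Bayes estimator requires marginals of a spin glass on that graph, and these are hard to compute in the worst case. Efficient substitutes have been found for one family of graphs at a time, and each relies on a feature of its family: expansion, planarity, small treewidth or Euclidean geometry.

El Alaoui~\cite{EA} asked whether efficient algorithms reach the information-theoretic limit on $\Z^d$. He gave a positive answer for the group $\Z_2$, in the presence of weak side information and under a regularity assumption on a free energy. Behind his question is a broader one, in which the graph is chosen by an adversary:
\begin{quote}
How large can the gap between efficient and optimal synchronization be on an \emph{arbitrary} graph?
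\end{quote}
We measure the gap in measurements per edge. The trivial bound is of order $\log n$, since that many measurements make every edge reliable. We show that the gap is at most an arbitrarily small fraction of the statistical threshold, plus $O(\log\log n)$.

Here is the setting. Let $\G$ be a finite group of order $k\ge2$, not necessarily abelian. Let $G=(V,E)$ be a simple graph with $n\ge3$ vertices and a fixed orientation of each edge. For $\sigma\in\G^V$ and $e=(x,y)$, write $\nabla_e\sigma=\sigma_x^{-1}\sigma_y$. The hidden labels $(\theta_x)_{x\in V}$ are independent and uniform. Fix $\delta\in(0,1)$. A \emph{measurement} of the edge $e$ is
\begin{equation}\label{eq:model}
\begin{cases}
\nabla_e\theta&\text{with probability }\delta,\\
\text{a uniform element of }\G&\text{with probability }1-\delta.
\end{cases}
\end{equation}
Measurements are independent given $\theta$. For $\G=\Z_2$ this is the channel of~\cite{AMMSS,EA}, with flip probability $p=(1-\delta)/2$.

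For nonnegative integers $m=(m_e)_{e\in E}$, let
\[
\err_{uv}(m)=\min_T\ \P\big(T\ne\theta_u^{-1}\theta_v\big),
\]
where $T$ ranges over all functions of $m_e$ measurements of each edge $e$. No computational restriction is imposed. A blind guess has error $1-1/k$.

\begin{theorem}\label{thm:main}
Fix $\G$, $\delta\in(0,1)$, $\eta\in(0,1]$ and $K\ge1$. There are a constant $C$ and a randomized polynomial-time algorithm with the following property. For every graph $G$ and every $m$, if each edge $e$ is measured at least
\[
(1+\eta)\,m_e+C\log\log n
\]
times, then the algorithm returns estimates $(T_{uv})_{u,v\in V}$ such that
\[
\P\big(T_{uv}\ne\theta_u^{-1}\theta_v\big)\le\err_{uv}(m)+n^{-K}\qquad\text{for all }u,v\in V.
\]
For every pair with $\err_{uv}(m)\le1-1/k-n^{-K}$, the bound improves to $\err_{uv}(m)/\log n+n^{-K}$.
\end{theorem}

The guarantee holds pair by pair. It therefore applies both to the average correlation studied in~\cite{EA} and to the worst-pair criterion of~\cite{AMMSS}. By the last assertion, an inverse polynomial advantage for the Bayes estimator becomes almost sure success for an efficient one.

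Theorem~\ref{thm:main} comes from a comparison with percolation that holds for general channels. Suppose that edge $e$ carries an observation $Y_e$ with density $Q_e(\,\cdot\mid\nabla_e\theta)$, independently given $\theta$. Its Bhattacharyya coefficient is
\[
z_e=\max_{g\ne g'}\int\sqrt{Q_e(y\mid g)\,Q_e(y\mid g')}\,dy .
\]
For $q\in(0,1]^E$, let $\Perc_q$ be bond percolation on $G$ in which $e$ is \emph{closed} with probability $q_e$. Running times count arithmetic operations and evaluations of the densities.

\begin{theorem}\label{thm:perc}
Fix $\G$, $\eta\in(0,1]$ and $K\ge1$. There are a constant $C$ and a randomized algorithm, with input $(G,q,Q,Y)$ and running time at most $n^C$, such that the following holds. Suppose that for some $\lambda\in(0,\frac12]$,
\begin{equation}\label{eq:hyp}
z_e\le\lambda\Big(\frac{q_e}{C\log n}\Big)^{1+\eta}\qquad\text{for all }e\in E.
\end{equation}
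Then every pair with $\Perc_q(u\conn v)\ge n^{-K}$ satisfies
\[
\P\big(T_{uv}\ne\theta_u^{-1}\theta_v\big)\le\lambda\,\Perc_q(u\nconn v)+n^{-K}.
\]
For all other pairs, the error probability is at most $1-1/k+n^{-K}$.
\end{theorem}

The algorithm works by sampling a posterior measure on a subgraph. When no vertex is cut off from the others, this subgraph is all of $G$.

\begin{theorem}\label{thm:sample}
In the setting of Theorem~\ref{thm:perc}, suppose that some $u$ satisfies $\Perc_q(u\conn v)\ge n^{-K}$ for all $v\in V$. Then one can generate, in time $n^C$, a configuration $\hat\theta\in\G^V$ with
\[
\E\,\TV\big(\mathrm{Law}(\hat\theta\mid Y),\mathrm{Law}(\theta\mid Y)\big)\le n^{-K}.
\]
In the setting of Theorem~\ref{thm:main}, such a sample can be generated in polynomial time whenever $\err_{uv}(m)\le1-1/k-n^{-K}$ for all pairs.
\end{theorem}

We record what these results give when each edge is observed only once.

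\begin{corollary}\label{cor}
Let $\G=\Z_2$, and fix $\eta\in(0,1]$ and $K\ge1$.
\begin{enumerate}
\item For Gaussian observations $Y_e=\sqrt{t_e}\,\nabla_e\theta+N(0,1)$, Theorem~\ref{thm:main} holds with the signal-to-noise ratio in place of the number of measurements.
\item Fix $p_0\in(0,\frac12)$, and measure each edge once. On any graph, every pair whose Bayes error at flip probability $p_0$ is at most $\frac12-n^{-K}$ is recovered in polynomial time, with probability $1-o(1)$, at any flip probability $p\le(\log n)^{-2-\eta}$.
\end{enumerate}
\end{corollary}

All four statements are proved in Section~\ref{sec:proofs}.

\section{Discussion and related work}\label{sec:related}

\noindent\textbf{Efficient algorithms.}
Abbe, Massouli\'e, Montanari, Sly and Srivastava~\cite{AMMSS} treat $\Z^d$ at small noise, and~\cite{EA} builds on their multiscale scheme. El Alaoui and Montanari~\cite{EM} show that local algorithms are optimal on amenable graphs once a small fraction of the labels is revealed. Globerson, Roughgarden, Sontag and Yildirim~\cite{GRSY} study how approximate recovery depends on the graph and give efficient algorithms for planar families. Foster, Reichman and Sridharan~\cite{FRS} use tree decompositions and noisy vertex labels. Semidefinite programming achieves exact recovery under a spectral gap condition~\cite{ABBS}. Repeated measurements on rings and grids are treated in~\cite{CKST}, and~\cite{CSG} gives statistical bounds for exact recovery on general graphs.

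The algorithm of Makarychev, Makarychev and Vijayaraghavan~\cite{MMV} runs on every graph. It approximates the number of violated edges up to an additive $n\,\mathrm{polylog}(n)$, and it recovers the labels under further assumptions on the graph. We know of no earlier result that compares an efficient estimator with the Bayes estimator on all graphs, beyond the trivial $\log n$ bound.

\smallskip\noindent\textbf{Information percolation.}
Abbe and Boix~\cite{AB} and Polyanskiy and Wu~\cite{PW} bound the information between two vertices by a connection probability. In the other direction, H\k{a}z{\l}a, Samorodnitsky and Sberlo~\cite{HSS} show that binary linear codes which correct erasures also correct errors, but their argument gives no efficient decoder. Theorem~\ref{thm:perc} is an efficient converse for graphs. For the channel~\eqref{eq:model} repeated $m$ times, the erasure probability in the impossibility bound and the coefficient $z_e$ have the same exponential rate in $m$. This is why the leading constant in Theorem~\ref{thm:main} can be taken arbitrarily close to one.

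\smallskip\noindent\textbf{Sources of the method.}
Lemma~\ref{lem:EST} is due to Easo, Severo and Tassion~\cite{EST}, as is the idea of counting cutsets by realizing each of them in a percolation configuration. We extend their count from cutsets to multiway cuts and use it to list the moves of a Markov chain. Bounding the probability of leaving a set by a sum over its boundary is a classical device, central to~\cite{DCT}. We combine it with a power inequality for increasing events from~\cite[Chapter~2]{Gri}.

Exchanging two samples along a disagreement component appears in~\cite{vdB,Hou}. Its use for a Poincar\'e inequality follows Jerrum and Sinclair~\cite{JS}, and discarding a small exceptional set from a warm start follows Lov\'asz and Simonovits~\cite{LS}. Disagreement components of equilibrium samples also underlie the recent low-temperature samplers of Galanis and \v{S}tefankovi\v{c}~\cite{GS}.

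\smallskip\noindent\textbf{What is not proved.}
We do not remove the $\log\log n$ term. Our results therefore do not locate the computational threshold when the statistical one is bounded, as it is on $\Z^d$. They also say little about dense graphs with very weak edges. They are asymptotically sharp when the threshold is much larger than $\log\log n$. This happens whenever information must cross many small cuts: by Proposition~\ref{prop:lower}, two vertices separated by $n^{\Omega(1)}$ disjoint cuts of size $w=o(\log n)$ require $\Omega(\log n/w)$ measurements per edge, whatever the rest of the graph is.

The $\log\log n$ term enters only in Proposition~\ref{prop:growth}, and it cannot be avoided there. Join $u$ to $v$ by $2^\ell$ disjoint paths of length $\ell\asymp\log n$. They are connected with probability at least $1-1/e$ when $q=\frac12$. Yet the midpoint of a path is connected to $u$ with constant probability only if edges are closed with probability $O(1/\log n)$. It remains open whether another algorithm achieves an additive constant. Finally, we have not optimized the constants, and the degree of the polynomial running time is of order $1/\eta$.

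\paragraph{Organization.}
Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:key} states four propositions and deduces the main results from them. The propositions are proved in Sections~\ref{sec:perc}, \ref{sec:post} and~\ref{sec:lower}.

\paragraph{Notation.}
We write $\Perc^H_r$ for percolation on a subgraph $H$ with closing probabilities $r_e$, and identify a configuration $\omega$ with its set of open edges. Products and inverses of $\G$-valued functions are taken pointwise, and $1$ is the identity of $\G$.

\section{The synchronization algorithm}\label{sec:alg}

The algorithm is run once for each root $u\in V$ and returns $(T_{uv})_{v\in V}$. We fix $u$ from now on.

We first define the sets of edges along which labels will be changed. Let $H$ be a connected subgraph containing $u$, and let $F\subseteq E(H)$. The quotient $H/F$ is the multigraph whose vertices are the components of $(V(H),F)$ and whose edges are the edges of $H$ joining distinct components. Its \emph{blocks} are the classes of edges under the relation ``equal, or on a common cycle'', where two parallel edges form a cycle. There are fewer than $n$ blocks, and two distinct vertices of $H/F$ are incident to at most one common block.

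An \emph{interface} of $H$ is a set $\Pi\subseteq E(H)$ that is a block of $H/F$ for some $F$. Its \emph{parts} are the components of $H\setminus\Pi$. It \emph{separates} two vertices if they lie in different parts. Minimal cutsets are the interfaces with two parts. We also set
\[
\Omega_H=\{\sigma\in\G^{V(H)}:\sigma_u=1\},\qquad \partial h=\{xy\in E(H):h_x\ne h_y\}\quad(h\in\Omega_H).
\]

\paragraph{1. Regularization.}
Let $\eps=n^{-K}/8$, $c_0=2^{-140}$ and $L=\lceil4\log(n/\eps)\rceil$. Put
\[
\tilde q_e=\max(q_e,\eps n^{-2}),\qquad r_e=\tilde q_e/L\le\tfrac12,\qquad w(\Pi)=\prod_{e\in\Pi}c_0r_e .
\]
Define three further parameters:
\[
\gamma=\Big(\frac{\eps}{6k}\Big)^2\Big(\frac{c_0\eps}{n^2L}\Big)^4,\qquad M=\frac k\gamma,\qquad\alpha=\Big(\frac{\eps^2}{n^5M^2}\Big)^{1/\eta}.
\]
Both $M$ and $1/\alpha$ are polynomial in $n$. The algorithm computes likelihoods with the smoothed channels
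\[
\widetilde Q_e(y\mid g)=(1-\gamma)Q_e(y\mid g)+\frac\gamma k\sum_{g'\in\G}Q_e(y\mid g'),
\]
whose likelihood ratios are at most $M$. Let $\mu_H$ be the probability measure on $\Omega_H$ given by
\[
\mu_H(\sigma)\propto\prod_{e\in E(H)}\widetilde Q_e(Y_e\mid\nabla_e\sigma).
\]

\paragraph{2. Ordering the edges.}
Start from $A=\{u\}$ and repeat the following. For each $x\in A$, estimate $\Perc_r^{G[A]}(u\conn x)$ from $\lceil32\log(2n^2/\eps)\rceil$ fresh percolation samples. Look for a vertex $x\in A$ that has an estimate of at least $5/8$ and a neighbor $y\notin A$. If there is none, stop. Otherwise insert the edge $xy$, then insert the other edges between $y$ and $A$ one at a time, and add $y$ to $A$.

This produces connected graphs $H_0\subset H_1\subset\dots\subset H_N$, each with one more edge than the last. Here $H_0$ is the single vertex $u$, and $H_N$ is an induced subgraph of $G$.

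\paragraph{3. Listing the moves.}
For each $i\ge1$, draw $R=\lceil\alpha^{-1}\log(n^3/(\alpha\eps))\rceil$ independent samples $\omega$ from $\Perc_r^{H_i}$. Let $\cL_i$ consist of all blocks $\Pi$ of the quotients $H_i/\omega$ that satisfy $w(\Pi)\ge\alpha$. The set of moves is
\begin{equation}\label{eq:moves}
\cM_i=\{h\in\Omega_{H_i}:\partial h\in\cL_i\}\cup\{1\}.
\end{equation}
It is closed under inversion. Steps 2 and 3 do not use the observations.

\paragraph{4. Sampling.}
Start from the only element of $\Omega_{H_0}$. For $i=1,\dots,N$, first give the new vertex of $H_i$, if there is one, a uniform label. Then perform $\lceil2|\cM_i|\alpha^{-\eta}\rceil$ steps of the following lazy Metropolis chain. With probability $\frac12$, do nothing. Otherwise choose $h\in\cM_i$ uniformly, and replace $\sigma$ by $h\sigma$ with probability
\[
\min\{1,\ \mu_{H_i}(h\sigma)/\mu_{H_i}(\sigma)\}.
\]
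Call the final configuration $\hat\sigma$.

\paragraph{5. Final estimates.}
Return $T_{uv}=\hat\sigma_v$ for $v\in V(H_N)$, and $T_{uv}=1$ for all other $v$.

\medskip
Each list $\cL_i$ has at most $nR$ members. Each member satisfies $2^{-|\Pi|}\ge w(\Pi)\ge\alpha$ and has at most $|\Pi|+1$ parts, so it contributes at most $k^{|\Pi|}\le\alpha^{-\log_2k}$ moves. The running time is therefore polynomial in $n$.

\section{Reliable subgraphs}\label{sec:key}

Call a connected subgraph $H$ containing $u$ \emph{reliable} if
\[
\Perc^H_r(u\conn x)\ge\tfrac14\qquad\text{for all }x\in V(H).
\]
The first proposition says that Step 2 stays within this class and still reaches everything that percolation reaches.

\begin{proposition}\label{prop:growth}
With probability at least $1-\eps$, all the graphs $H_0,\dots,H_N$ are reliable and
\[
\Perc_{\tilde q}\big(u\conn V\setminus V(H_N)\big)\le\eps .
\]
\end{proposition}

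The second says that a reliable graph has few interfaces, and that percolation finds them.

\begin{proposition}\label{prop:count}
Let $H$ be reliable.
\begin{enumerate}
\item Every interface $\Pi$ satisfies $\Perc^H_r(\Pi\text{ is a block of }H/\omega)\ge w(\Pi)$. Consequently $\sum_\Pi w(\Pi)\le n$.
\item For every $v\in V(H)$, the sum of $w(\Pi)$ over the interfaces separating $u$ and $v$ is at most $\Perc^H_r(u\nconn v)$.
\end{enumerate}
\end{proposition}

The third concerns the posterior. For $\sigma,\tau\in\Omega_H$, let
\[
D(\sigma,\tau)=\{e\in E(H):\nabla_e\sigma\ne\nabla_e\tau\},
\]
and let $\cB(\sigma,\tau)$ be the set of blocks of $H/(E(H)\setminus D(\sigma,\tau))$. We write $\widetilde\E$ for expectation when the observations are generated by the channels $\widetilde Q_e$, and $\tilde z_e$ for the Bhattacharyya coefficients of these channels.

\begin{proposition}\label{prop:post}
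Let $H$ be any connected subgraph containing $u$, and write $\mu=\mu_H$.
\begin{enumerate}
\item If $\sigma_v\ne\tau_v$, then some member of $\cB(\sigma,\tau)$ separates $u$ and $v$.
\item Every interface $\Pi$ satisfies $\widetilde\E\,\mu^{\otimes2}\big(\Pi\in\cB(\sigma,\tau)\big)\le\prod_{e\in\Pi}k\tilde z_e$.
\item Let $\cL$ be a set of interfaces, let $\cM$ be the associated set of moves as in~\eqref{eq:moves}, and let $P$ be the chain of Step 4. Put $\beta=\mu^{\otimes2}(\cB(\sigma,\tau)\not\subseteq\cL)$. For every probability measure $\nu\le M\mu$ and every $t\ge1$,
\[
\TV(\nu P^t,\mu)\le\frac M2\sqrt{\beta+\frac{2n|\cM|}{t}} .
\]
\end{enumerate}
\end{proposition}

The last is a form of the information--percolation bound of~\cite{AB,PW}. We include its short proof in Section~\ref{sec:lower}.

\begin{proposition}\label{prop:lower}
Suppose that $\int\min\{Q_e(y\mid g),Q_e(y\mid g')\}\,dy\ge q_e$ for all $e,g,g'$. Then the Bayes error for $\theta_u^{-1}\theta_v$ satisfies
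\[
\err_{uv}\ge\tfrac14\,\Perc_q(u\nconn v)\qquad\text{and}\qquad\err_{uv}\ge1-\tfrac1k-\sqrt{\Perc_q(u\conn v)} .
\]
\end{proposition}

\subsection{An overview of the main ideas of the proof}

We maintain a posterior sample while the edges are inserted one by one. Their order matters. Even if the final graph is deep in its ordered phase, a random order passes through a critical regime, where two posterior samples can disagree along very large interfaces.

Step 2 avoids that regime. Suppose percolation leaves a set $A$ with inverse polynomial probability. Then it reaches some particular boundary vertex inside $A$ with inverse polynomial probability. Dividing all closing probabilities by a multiple of $\log n$ raises this probability to a constant, so the growth can continue. This factor $\log n$ costs $O(\log\log n)$ measurements.

In a reliable graph the weights $w(\Pi)$ sum to at most $n$, while an interface appears between two posterior samples with probability at most $w(\Pi)^{1+\eta}$. Thus, with high probability, only polynomially many interfaces are relevant. One sample can be turned into the other by crossing them one at a time. Changing the second sample in the opposite way keeps the product of the two posterior weights constant, which gives polynomial mixing from a warm start. No property of the geometry of $G$ is used.

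\subsection{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Replacing $q$ by $\tilde q$ changes every percolation probability by at most $\eps$. Replacing $Q$ by $\widetilde Q$ changes the law of $(\theta,Y)$ by at most $n^2\gamma\le\eps$ in total variation.

Let $\tilde\lambda=\max(\lambda,\eps)\le\frac12$, and take $C$ so large that $C\log n\ge2kL/c_0$ for all $n\ge3$. Then~\eqref{eq:hyp} gives $kz_e\le\frac12\tilde\lambda(c_0r_e)^{1+\eta}$. Subadditivity of the square root and the Cauchy--Schwarz inequality give $\tilde z_e\le z_e+3\sqrt\gamma$. Our choice of $\gamma$ gives $3k\sqrt\gamma\le\frac12\eps(c_0r_e)^2$. Therefore
\begin{equation}\label{eq:zw}
\prod_{e\in\Pi}k\tilde z_e\le\tilde\lambda\,w(\Pi)^{1+\eta}\qquad\text{for every nonempty }\Pi\subseteq E.
\end{equation}

\emph{The lists.} Suppose that the conclusions of Proposition~\ref{prop:growth} hold. By Proposition~\ref{prop:count}, each $H_i$ has at most $n/\alpha$ interfaces of weight at least $\alpha$. Step 3 misses a given one with probability at most $e^{-\alpha R}$. Since $N\le n^2$, it misses none with probability at least $1-\eps$. So Steps 2 and 3 both succeed with probability at least $1-2\eps$. We condition on a successful outcome. This does not affect the law of $(\theta,Y)$.

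\emph{The sampler.} Let $\beta_i$ be the quantity $\beta$ for $H_i$ and $\cL_i$. By Propositions~\ref{prop:post}(2) and~\ref{prop:count}(1), together with~\eqref{eq:zw},
\[
\widetilde\E\,\beta_i\le\sum_{\Pi:\,w(\Pi)<\alpha}w(\Pi)^{1+\eta}\le n\alpha^\eta .
\]
Let $\nu_i$ be $\mu_{H_{i-1}}$, extended by a uniform label if $H_i$ has a new vertex. The measure $\mu_{H_i}$ is obtained from $\nu_i$ by multiplying by one likelihood factor and normalizing. Hence $\nu_i\le M\mu_{H_i}$, and Proposition~\ref{prop:post}(3) applies. Markov kernels contract total variation, so the errors of the $N$ stages add. By Jensen's inequality,
\begin{equation}\label{eq:tv}
\widetilde\E\,\TV\big(\mathrm{Law}(\hat\sigma\mid Y),\mu_{H_N}\big)\le\sum_{i=1}^N\frac M2\,\widetilde\E\sqrt{\beta_i+n\alpha^\eta}\le\frac{n^2M}{2}\sqrt{2n\alpha^\eta}\le\eps .
\end{equation}

\emph{The estimates.} Write $H=H_N$ and let $v\in V(H)$. In the smoothed model, $(\theta_u^{-1}\theta_x)_{x\in V(H)}$ has conditional law $\mu_H$ given the observations on $H$. An exact sample from $\mu_H$ is therefore wrong at $v$ with probability $\widetilde\E\,\mu_H^{\otimes2}(\sigma_v\ne\tau_v)$. Propositions~\ref{prop:post}(1,2) and~\ref{prop:count}(2), together with~\eqref{eq:zw}, bound this by
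\[
\tilde\lambda\sum_{\Pi\text{ separates }u,v}w(\Pi)\le\tilde\lambda\,\Perc_r^H(u\nconn v).
\]
Since $r\le\tilde q$ and $H$ is induced, Proposition~\ref{prop:growth} gives
\[
\Perc_r^H(u\nconn v)\le\Perc_{\tilde q}^H(u\nconn v)\le\Perc_{\tilde q}(u\nconn v)+\eps\le\Perc_q(u\nconn v)+2\eps .
\]
We add $\eps$ for~\eqref{eq:tv}, $\eps$ for the change of channels, and $\eps$ for the change from $\lambda$ to $\tilde\lambda$. The conditional error probability of $T_{uv}$ in the original model is then at most $\lambda\Perc_q(u\nconn v)+5\eps$.

If $v\notin V(H)$, then $\Perc_q(u\conn v)\le2\eps<n^{-K}$, and the conditional error probability is $1-1/k$. Removing the conditioning costs $2\eps$. Both claims follow, because $7\eps\le n^{-K}$ and $\lambda\le1-1/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b=(1-\delta)/k$ and $a=\delta+b$. One measurement has Bhattacharyya coefficient $z=2\sqrt{ab}+(k-2)b\in(0,1)$, and $j$ measurements have coefficient $z^j$.

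Fix $g\ne g'$, and let $P_g,P_{g'}$ be the laws of $j$ measurements with these inputs. Let $S$ be the number of measurements equal to $g$ minus the number equal to $g'$. Then
\[
\min(P_g,P_{g'})=\sqrt{P_gP_{g'}}\;(b/a)^{|S|/2}.
\]
Under the product probability measure $z^{-j}\sqrt{P_gP_{g'}}$, the values $g$ and $g'$ are equally likely. Conditioning on how many measurements take one of these two values shows that $|S|\le1$ has probability at least $1/(j+1)$. Hence there is $c=c(\G,\delta,\eta)\in(0,1]$ such that
\begin{equation}\label{eq:overlap}
\sum\min(P_g,P_{g'})\ge\frac{\sqrt{b/a}}{j+1}\,z^j\ge c\,z^{(1+\eta/3)j}\qquad\text{for all }j\ge0.
\end{equation}
So Proposition~\ref{prop:lower} applies to $\err_{uv}(m)$ with $q_e=c\,z^{(1+\eta/3)m_e}$.

Apply Theorem~\ref{thm:perc} with this $q$, with $\lambda=1/(4\log n)$, and with parameters $\eta/3$ and $K'=2K+2$. Since $(1+\eta/3)^2\le1+\eta$, condition~\eqref{eq:hyp} holds once the constant in Theorem~\ref{thm:main} is large enough. There are two cases.

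If $\Perc_q(u\conn v)\ge n^{-K'}$, the error probability is at most
\[
\lambda\,\Perc_q(u\nconn v)+n^{-K'}\le\frac{\err_{uv}(m)}{\log n}+n^{-K}.
\]
Otherwise $\err_{uv}(m)\ge1-1/k-n^{-K-1}$, so the last assertion of the theorem does not concern this pair. Its error probability is at most $1-1/k+n^{-K'}\le\err_{uv}(m)+n^{-K}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Run the algorithm from the given root $u$. If Steps 2 and 3 succeed, every vertex belongs to $H_N$, so $H_N=G$. By~\eqref{eq:tv}, the laws of $(Y,\hat\sigma)$ and $(Y,\theta_u^{-1}\theta)$ are within $3\eps$ in total variation in the smoothed model. They are within $5\eps$ in the original model. Since $\theta_u$ is uniform and independent of $(Y,\theta_u^{-1}\theta)$, we obtain $\hat\theta$ by multiplying $\hat\sigma$ on the left by an independent uniform element of $\G$.

For the last assertion, take $q$ and $K'$ as in the proof of Theorem~\ref{thm:main}. Proposition~\ref{prop:lower} then gives $\Perc_q(u\conn v)\ge n^{-2K}\ge n^{-K'}$ for all pairs.
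\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The Gaussian channel with parameter $t$ has Bhattacharyya coefficient $e^{-t/2}$. The minimum of its two densities has integral $2\P(N(0,1)>\sqrt t)\ge c\,e^{-(1+\eta/3)t/2}$. This replaces~\eqref{eq:overlap}, and the rest of the proof of Theorem~\ref{thm:main} is unchanged.

For the second claim, Proposition~\ref{prop:lower} with $q_e=2p_0$ gives $\Perc_q(u\conn v)\ge n^{-2K}$. At flip probability $p$ we have $z_e\le2\sqrt p\le2(\log n)^{-1-\eta/2}$. For large $n$, Theorem~\ref{thm:perc} applies with parameters $\eta/4$ and $2K$, and with $\lambda=O((\log n)^{-\eta/4})$.
\end{proof}

\section{Percolation estimates}\label{sec:perc}

We use Harris' inequality: increasing events are positively correlated under a product measure~\cite[Chapter~2]{Gri}.

\subsection{Proof of Proposition~\ref{prop:growth}}

Step 2 computes at most $n^2$ estimates. By Hoeffding's inequality, with probability at least $1-\eps$ all of them are accurate to within $1/8$. We work on this event.

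Inserting an edge cannot decrease a connection probability. A new vertex $y$ is first attached to a vertex $x$ whose connection probability is at least $1/2$. The edge $xy$ is open with probability at least $1/2$, independently of the earlier edges. So $y$ has connection probability at least $1/4$, and every $H_i$ is reliable by induction.

Let $H=H_N$, and let $x\in V(H)$ have a neighbor outside $V(H)$. The procedure has stopped, so $\Perc^H_r(u\conn x)\le3/4$. Take $L$ independent samples from $\Perc^H_r$. In their intersection, edges are open independently with probabilities $(1-r_e)^L\ge1-\tilde q_e$. If the intersection connects $u$ to $x$, then each of the $L$ samples does. Therefore
\[
\Perc^H_{\tilde q}(u\conn x)\le\Perc^H_r(u\conn x)^L\le(3/4)^L\le\eps/n .
\]
Because $H$ is induced, an open path from $u$ that leaves $V(H)$ first reaches such a vertex $x$ using only edges of $H$. A union bound over $x$ completes the proof.\qed

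\subsection{Proof of Proposition~\ref{prop:count}}

We start with two facts about blocks. The first is used again in Section~\ref{sec:post}.

\begin{lemma}\label{lem:block}
Let $\Pi$ be a block of $H/F$.
\begin{enumerate}
\item Each part of $\Pi$ contains exactly one component of $(V(H),F)$ that is incident to $\Pi$.
\item Let $F'\subseteq E(H)\setminus\Pi$. Suppose that, in each part, all endpoints of edges of $\Pi$ lie in a single component of $(V(H),F')$. Then $\Pi$ is a block of $H/F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each part is a union of components of $(V(H),F)$, and it is incident to $\Pi$ because $H$ is connected. Suppose that a part contained two components incident to $\Pi$. Then $H/F$ would contain a path outside $\Pi$ between two distinct vertices of the block. A shortest such path, together with a path inside the block, is a cycle with edges both in and outside $\Pi$. This contradicts the definition of a block.

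For the second claim, the first shows that the edges of $\Pi$ form the same multigraph in $H/F'$ as in $H/F$. So they lie in one block of $H/F'$. The image of each part in $H/F'$ meets these edges in a single vertex, and no other edge leaves it. Hence no cycle of $H/F'$ has edges both in and outside $\Pi$.
\end{proof}

\begin{lemma}[Easo, Severo and Tassion~\cite{EST}]\label{lem:EST}
Consider percolation on a finite connected graph $S$ in which each edge is open with probability at least $\frac12$. Let $W\subseteq V(S)$ satisfy $\Perc(x\conn W)\ge\frac14$ for every vertex $x$. Then all vertices of $W$ lie in one cluster with probability at least $2^{-35|W|}$.
\end{lemma}

\begin{proof}
We choose vertices $x_1,x_2,\dots$ and write $X_j=\{x_1,\dots,x_j\}$, with $X_0=\emptyset$. The vertex $x_1$ is arbitrary. Suppose that some vertex is connected to $X_j$ with probability less than $1/8$. Since $S$ is connected, there are adjacent vertices $y,y'$ with
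\[
\Perc(y\conn X_j)\ge\tfrac18>\Perc(y'\conn X_j).
\]
Set $x_{j+1}=y'$. Harris' inequality gives $\Perc(x_{j+1}\conn X_j)\ge1/16$. The process ends at a set $X_s$ to which every vertex is connected with probability at least $1/8$.

For each $j\le s$, the event $\{x_j\conn W,\ x_j\nconn X_{j-1}\}$ has probability at least $1/8$. The indices for which it occurs correspond to distinct clusters meeting $W$, so there are at most $|W|$ of them. Taking expectations gives $s\le8|W|$.

If $x_j\conn X_{j-1}$ for all $2\le j\le s$, and $y\conn X_s$ for all $y\in W$, then $W$ lies in one cluster. By Harris' inequality, this happens with probability at least $16^{-s}8^{-|W|}\ge2^{-35|W|}$.
\end{proof}

Now fix an interface $\Pi$ of the reliable graph $H$, and a vertex $v\in V(H)$. Let $W$ consist of $u$, $v$ and the endpoints of the edges of $\Pi$. Then $|W|\le2|\Pi|+2\le4|\Pi|$. Let $\mathcal A_\Pi$ be the event that all edges of $\Pi$ are closed and that, for every part $S$, the set $W\cap S$ lies in one open cluster of $S$.

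An open path from $x\in S$ to $u$ meets $W\cap S$ before it can leave $S$. Reliability therefore gives $\Perc^S_r(x\conn W\cap S)\ge1/4$, and Lemma~\ref{lem:EST} applies to every part. The parts and $\Pi$ have disjoint edge sets, so
\[
\Perc^H_r(\mathcal A_\Pi)\ge2^{-35|W|}\prod_{e\in\Pi}r_e\ge w(\Pi).
\]
On $\mathcal A_\Pi$, the set $\Pi$ is a block of $H/\omega$ by Lemma~\ref{lem:block}(2). Since $H/\omega$ has fewer than $n$ blocks, the first claim follows.

Suppose in addition that $\Pi$ separates $u$ and $v$. On $\mathcal A_\Pi$, the clusters of $u$ and $v$ are distinct vertices of $H/\omega$, and both are incident to $\Pi$. At most one block has this property. The events $\mathcal A_\Pi$, for $\Pi$ separating $u$ and $v$, are therefore disjoint subsets of $\{u\nconn v\}$. This proves the second claim.\qed

\section{Posterior measures}\label{sec:post}

This section proves Proposition~\ref{prop:post}. Write $\Omega=\Omega_H$. Since $H$ is connected, an element of $\Omega$ is determined by its ratios along the edges. For $e=(x,y)$ we have $\nabla_e(h\sigma)=\sigma_x^{-1}h_x^{-1}h_y\sigma_y$, and so
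\begin{equation}\label{eq:D}
D(\sigma,h\sigma)=\partial h .
\end{equation}
In particular, every edge of $D=D(\sigma,\tau)$ joins two distinct components of $H\setminus D$. The blocks in $\cB(\sigma,\tau)$ therefore partition $D$.

\subsection{Exchanging two samples along an interface}

\begin{lemma}\label{lem:swap}
Let $\Pi\in\cB(\sigma,\tau)$. There is a unique pair $(\sigma^\Pi,\tau^\Pi)\in\Omega^2$ with
\[
(\nabla_e\sigma^\Pi,\nabla_e\tau^\Pi)=
\begin{cases}
(\nabla_e\tau,\nabla_e\sigma)&\text{if }e\in\Pi,\\
(\nabla_e\sigma,\nabla_e\tau)&\text{if }e\notin\Pi.
\end{cases}
\]
The map $(\sigma,\tau)\mapsto(\sigma^\Pi,\tau^\Pi)$ is an involution of $\{(\sigma,\tau):\Pi\in\cB(\sigma,\tau)\}$. It preserves $D(\sigma,\tau)$ and the product $\mu(\sigma)\mu(\tau)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:D}, the function $g=\tau\sigma^{-1}$ is constant on each component of $H\setminus D(\sigma,\tau)$. By Lemma~\ref{lem:block}(1), within each part it takes a single value on the endpoints of $\Pi$. Let $h$ take that value on the whole part. Then $h\sigma$ has the ratios of $\tau$ on $\Pi$ and the ratios of $\sigma$ elsewhere. Set $\sigma^\Pi=h_u^{-1}h\sigma$, and construct $\tau^\Pi$ symmetrically. The remaining claims hold because $\mu$ is proportional to a product of functions of the individual ratios.
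\end{proof}

Fix an order on the interfaces, and list $\cB(\sigma,\tau)$ as $\Pi_1,\dots,\Pi_s$, where $s<n$. Exchanging along these interfaces in turn gives pairs
\begin{equation}\label{eq:path}
(\sigma,\tau)=(\sigma^{(0)},\tau^{(0)}),\ (\sigma^{(1)},\tau^{(1)}),\ \dots,\ (\sigma^{(s)},\tau^{(s)})=(\tau,\sigma).
\end{equation}
By~\eqref{eq:D}, $\sigma^{(j)}=h^{(j)}\sigma^{(j-1)}$ for some $h^{(j)}\in\Omega$ with $\partial h^{(j)}=\Pi_j$. If $\sigma_v\ne\tau_v$, then $h^{(j)}_v\ne1=h^{(j)}_u$ for some $j$, and $\Pi_j$ separates $u$ and $v$. This proves item 1.

\subsection{The Peierls estimate}

Let $\xi,h\in\Omega$ with $\partial h=\Pi$. We claim that
\begin{equation}\label{eq:min}
\mu^{\otimes2}\big(\Pi\in\cB(\sigma,\tau),\ \sigma=\xi,\ \sigma^\Pi=h\xi\big)\le\min\{\mu(\xi),\mu(h\xi)\}.
\end{equation}
The event is contained in $\{\sigma=\xi\}$, which gives the first bound. The measure-preserving involution of Lemma~\ref{lem:swap} maps it into $\{\sigma=h\xi\}$, which gives the second.

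Bound the minimum by the geometric mean and average over the observations. By Bayes' rule,
\[
\widetilde\E\sum_{\xi\in\Omega}\sqrt{\mu(\xi)\mu(h\xi)}=\frac1{|\Omega|}\sum_{\xi\in\Omega}\ \prod_{e\in E(H)}\int\sqrt{\widetilde Q_e(y\mid\nabla_e\xi)\,\widetilde Q_e(y\mid\nabla_e(h\xi))}\,dy\le\prod_{e\in\Pi}\tilde z_e .
\]
There are at most $k^{|\Pi|}$ functions $h\in\Omega$ with $\partial h=\Pi$. Summing~\eqref{eq:min} over $\xi$ and $h$ proves item 2.

\subsection{Mixing from a warm start}

The chain $P$ is reversible with respect to $\mu$. It is lazy, so its spectrum lies in $[0,1]$. Its Dirichlet form is
\[
\cE(f)=\langle f,(I-P)f\rangle_\mu=\frac1{4|\cM|}\sum_{\xi\in\Omega}\sum_{h\in\cM}\min\{\mu(\xi),\mu(h\xi)\}\big(f(h\xi)-f(\xi)\big)^2 .
\]
We show that every $f:\Omega\to[0,M]$ satisfies
\begin{equation}\label{eq:poincare}
\var_\mu(f)\le2n|\cM|\,\cE(f)+\beta M^2 .
\end{equation}
Write $\var_\mu(f)=\frac12\sum_{\sigma,\tau}\mu(\sigma)\mu(\tau)(f(\sigma)-f(\tau))^2$. The pairs with $\cB(\sigma,\tau)\not\subseteq\cL$ contribute at most $\beta M^2$. For the other pairs, the path~\eqref{eq:path} and the Cauchy--Schwarz inequality give
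\[
\big(f(\sigma)-f(\tau)\big)^2\le n\sum_{j=1}^s\big(f(\sigma^{(j-1)})-f(\sigma^{(j)})\big)^2 .
\]
Fix the disagreement set $D$ and the index $j$. By Lemma~\ref{lem:swap}, the map $(\sigma,\tau)\mapsto(\sigma^{(j-1)},\tau^{(j-1)})$ is a measure-preserving bijection of the pairs with disagreement set $D$. The remaining contribution is therefore at most
\[
\frac n2\sum_{\Pi\in\cL}\ \sum_{(\sigma,\tau):\,\Pi\in\cB(\sigma,\tau)}\mu(\sigma)\mu(\tau)\big(f(\sigma)-f(\sigma^\Pi)\big)^2 .
\]
Group the terms according to the value $(\xi,h\xi)$ of $(\sigma,\sigma^\Pi)$, noting that $h$ determines $\Pi=\partial h$. By~\eqref{eq:min}, the result is at most $2n|\cM|\,\cE(f)$. This proves~\eqref{eq:poincare}.

Let $f_j$ be the density of $\nu P^j$ with respect to $\mu$. By reversibility $f_j=P^jf_0$, so $0\le f_j\le M$. Moreover,
\[
\var_\mu(f_j)-\var_\mu(f_{j+1})=\langle f_j,(I-P^2)f_j\rangle_\mu\ge\cE(f_j).
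\]
Hence some $j<t$ has $\cE(f_j)\le M^2/t$. For this $j$, inequality~\eqref{eq:poincare} yields
\[
\var_\mu(f_t)\le\var_\mu(f_j)\le M^2\Big(\frac{2n|\cM|}t+\beta\Big).
\]
Item 3 follows from $\TV(\nu P^t,\mu)\le\frac12\sqrt{\var_\mu(f_t)}$.\qed

\section{The statistical lower bound: proof of Proposition~\ref{prop:lower}}\label{sec:lower}

Let $X$ have any law on $\G$, and let $Y_e\sim Q_e(\,\cdot\mid X)$. Given $Y_e$, draw $X'$ independently from the conditional law of $X$. The kernel from $X$ to $X'$ is reversible, and any two of its rows are within $1-q_e$ in total variation. It therefore contracts the oscillation of a function by the factor $1-q_e$, and its eigenvalues on mean-zero functions are at most $1-q_e$. Thus every function $f$ satisfies
\begin{equation}\label{eq:sdpi}
\var\big(\E[f(X)\mid Y_e]\big)=\operatorname{cov}\big(f(X),f(X')\big)\le(1-q_e)\var\big(f(X)\big).
\end{equation}
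Equality holds for the erasure channel that reveals $X$ with probability $1-q_e$.

Let $\phi$ be a real function of $\theta$, and let $\mathcal F$ be generated by the observations on the edges other than $e$. Apply~\eqref{eq:sdpi} conditionally on $\mathcal F$, with $X=\nabla_e\theta$ and $f(X)=\E[\phi\mid X,\mathcal F]$. This shows that $\E\big[\E[\phi\mid Y]^2\big]$ cannot decrease when the channel on $e$ is replaced by the erasure channel. We make this replacement on every edge in turn.

In the erasure model, $\theta_u^{-1}\theta_v$ is known if revealed edges connect $u$ to $v$, and it is uniform otherwise. Let $\pi_g=\P(\theta_u^{-1}\theta_v=g\mid Y)$ in the original model. Taking for $\phi$ the indicators of the events $\{\theta_u^{-1}\theta_v=g\}$ and summing over $g$, we obtain
\[
\E\sum_{g\in\G}\pi_g^2\le\frac1k+\Big(1-\frac1k\Big)\Perc_q(u\conn v).
\]
The Bayes error is $\E[1-\max_g\pi_g]$. The first bound follows from $1-\sum_g\pi_g^2\le2(1-\max_g\pi_g)$ and $k\ge2$. The second follows from $(\max_g\pi_g-1/k)^2\le\sum_g\pi_g^2-1/k$ and Jensen's inequality.\qed

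\end{document}
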